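\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amssymb, amsfonts, enumerate}
\usepackage[colorlinks=true,linkcolor=blue,urlcolor=blue]{hyperref}
\usepackage{dsfont}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\def \E{\mathsf{E}}
\def \P{\mathsf{P}}
\def \K{\mathsf{K}}
\def \R{\mathbb{R}}
\def \C{\mathcal{C}}
\def \one{\mathds{1}}
\def\d{\mathrm{d}}

\title[Inventory Control with Correlated Demands]{An Approximation Scheme for Inventory Control with Arbitrarily Correlated Demands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We study the periodic-review inventory problem with backlogging, a lead time, and arbitrarily correlated demands and forecasts. The best worst-case guarantee known to us for this problem is the factor $2$ of the dual-balancing policy. Given a simulator of the model, we construct a policy whose expected cost is within a factor $1+\varepsilon$ of the optimum. Its running time is polynomial in the horizon and in the ratio of the cost rates, and quasi-polynomial in $1/\varepsilon$. The policy tracks an approximate base capacity, which is computed from a penalized backward equation under a tilted prior. For policies that use only the current demand forecasts, as dual-balancing does, we show that the best possible guarantee is $e/(e-1)$, and we give an explicit policy attaining it.
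\end{abstract}

\maketitle

{\textbf{MSC2010 subject classification}}: 90B05, 93E20, 68W25, 60G40.

\section{Introduction}

The multiperiod inventory problem with random demands is one of the basic models of Operations Research (see the monograph of Zipkin \cite{Z}). Base-stock policies are optimal for it, but the base-stock level depends on everything that is known about future demands. When demands are independent, exact computation is already intractable, although fully polynomial approximation schemes are available, both for explicitly given distributions \cite{HKMOS} and for distributions accessed by sampling \cite{LRS}. When demands are correlated, or forecasts are revised over time \cite{IZ}, the state of the dynamic program can be the entire history. The sampling methods of multistage stochastic programming \cite{SS} then require a fixed number of periods.

Levi, P\'al, Roundy and Shmoys \cite{LPRS} obtained the first worst-case guarantee for general correlated demands. Their dual-balancing policy costs at most twice the optimum, whereas the myopic policy can be arbitrarily bad. The factor $2$ was later extended to capacitated and lost-sales models \cite{LRST, LJN}, and a look-ahead policy with the same guarantee was found by Truong \cite{Tr}. To the best of our knowledge, it has remained open whether the factor $2$ can be improved for the basic model, and in particular whether that model admits a polynomial-time approximation scheme. In this paper we answer both questions in the affirmative.

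Our problem is related to the theory of irreversible investment. Cumulative orders form a nondecreasing adapted process, just as installed capacity does. Building on Bank and El Karoui \cite{BE} and Riedel and Su \cite{RS}, Ferrari, Li and Riedel \cite{FLR} treat such controls under multiple priors and without Markov assumptions. They use first-order conditions to identify the optimal plan with the running supremum of a \emph{base capacity}. This process solves a backward equation under a worst-case prior. We adopt the notion of a base capacity, and our policy tracks an approximate one.

Our first result is a stable version of the first-order conditions. A base capacity that violates them in one direction only, and by at most a fraction $\delta$ of the marginal holding cost, loses at most a factor $1/(1-\delta)$. This bound does not deteriorate with the horizon.

We then show that such a base capacity can be computed (Theorem \ref{thm:main}). For each candidate level we pass to a prior that weights a scenario by the cost of storing the marginal unit in it. In contrast to \cite{FLR}, this prior is selected for the purpose of computation and is not a worst case. Under it, a penalized backward equation becomes a stopping problem whose number of steps depends on $\varepsilon$ only, and whose transitions can be sampled exactly. The result is a $(1+\varepsilon)$-optimal policy that makes
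$$\mathrm{poly}(T,\lambda)\,\exp\big(O(\log^3(2/\varepsilon))\big)$$
calls to a simulator in expectation. Here $T$ is the horizon and $\lambda$ is the ratio of the largest to the smallest cost rate. The demands need only be nonnegative and integrable. Combined with a search for the worst-case prior, the scheme also applies to a firm that hesitates between finitely many demand models.

A simulator generates future forecasts as well as future demands. Dual-balancing needs less, namely the current conditional law of the demands. We prove that with this information the best possible guarantee is exactly $e/(e-1)\approx 1.582$, and that an explicit deterministic policy attains it (Theorems \ref{thm:upper} and \ref{thm:lower}).

Several of our tools are known. The decomposition of an inventory problem into single units is due to Axs\"ater \cite{Ax} and Muharremoglu and Tsitsiklis \cite{MT}. Changing measure by a supermartingale goes back to F\"ollmer \cite{Fo}, stopping at Poisson times to Dupuis and Wang \cite{DW}, and our sampler is a Bernoulli race in the sense of \cite{DHKN}. For a single unit, the constant $e/(e-1)$ is that of the ski-rental problem \cite{KMMO} and of its supermartingale extension by Ma and Tzamos \cite{MaT}. Goldberg and Chen \cite{GC} approximate non-Markovian stopping problems by nested simulation, and Zhang and Jaillet \cite{ZJ} treat multistage convex programs. Those guarantees are additive, or depend on moment bounds. They do not give a ratio for our problem, because the optimal cost can be negligible compared with the cost of a single wrong decision.

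The paper proceeds as follows. Section \ref{sec:setting} describes the model. Section \ref{sec:FOC} contains the exact and the approximate first-order conditions. The approximation scheme is constructed in Section \ref{sec:scheme}, and Section \ref{sec:forecast} treats policies based on forecasts only. A simulation lemma is proved in Appendix \ref{app}.

\section{Setting and Problem Formulation}
\label{sec:setting}

A firm can place orders in the periods $t=1,\dots,T$. An order arrives $L\geq 0$ periods later, and unmet demand is backlogged. At the beginning of period $t$ the firm observes a signal $Z_t$ in a standard Borel space. The signal contains the past demands and any other news. A final variable $Z_{T+1}$ contains all the remaining demands. The law $\P$ of the \emph{scenario} $(Z_1,\dots,Z_{T+1})$ is given by arbitrary history-dependent transition kernels.

We set $\mathcal{F}_t:=\sigma(Z_1,\dots,Z_t)$, and we call a history $(z_1,\dots,z_t)$ a \emph{node} of time $t$. The conditional probability $\P_t$ and expectation $\E_t$ given $\mathcal{F}_t$ are computed from the kernels, and are thus defined at every node. For a function $\varphi$ on the nodes, $\varphi_t$ denotes its value at the current node of time $t$.

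Let $S_t$ be the total demand of the periods $1,\dots,t+L$, minus the initial inventory position. It is a function of the scenario and need not be $\mathcal{F}_t$-measurable. An \emph{ordering plan} is an adapted process $0=I_0\leq I_1\leq\dots\leq I_T$, where $I_t$ is the total quantity ordered up to period $t$. The net inventory at the end of period $t+L$ is $I_t-S_t$. With holding rates $h_t$ and backlogging rates $p_t$, the expected cost of $I$ is
\begin{equation}
\label{cost}
\C(I):=\E\bigg[\sum_{t=1}^T\Big(h_t(I_t-S_t)^+ + p_t(S_t-I_t)^+\Big)\bigg],
\end{equation}
and the firm's problem is
\begin{equation}
\label{OC}
\C^{\star}:=\inf_I\C(I).
\end{equation}
We allow \emph{randomized} plans, which also depend on random numbers independent of the scenario. The following conditions are in force throughout.

\begin{assumption}
\label{a1}
\hspace{10cm}
\begin{itemize}
\item[(1)] The variables $S_t$ are integrable, and $S_1\leq S_2\leq\dots\leq S_T$;
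\item[(2)] The rates are deterministic and satisfy $1\leq h_t,p_t\leq\lambda$.
\end{itemize}
\end{assumption}

Condition (1) expresses that demands are integrable and nonnegative. For positive rates, condition (2) is a choice of currency. In Section \ref{sec:scheme} the model is accessed only in the following way.

\begin{assumption}
\label{a2}
There is a simulator which, given a node of time $t\in\{0,\dots,T\}$, returns an independent scenario drawn from $\P_t$, together with its values $S_1,\dots,S_T$.
\end{assumption}

We measure running time by the number of simulator calls and of arithmetic operations, comparisons and uniform random numbers used.

\section{First-order Conditions and Base Capacity Policies}
\label{sec:FOC}

In this section we describe the optimal plan, and we determine how accurately its first-order conditions have to be solved.

Fix a level $x\in\R$, which we omit from the notation when no confusion can arise. Define
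\begin{equation}
\label{defs}
\pi_t:=\P_t(S_t\geq x),\qquad b_t:=p_t\pi_t,\qquad \eta_t:=h_t\one_{\{S_t<x\}},\qquad H_t:=\E_t\bigg[\sum_{s=t}^T\eta_s\bigg],
\end{equation}
with $H_{T+1}:=0$. Thus $b_t$ is the expected cost of not having ordered the unit at level $x$ by time $t$, and $H_t$ is the expected total cost of storing that unit if it is ordered at time $t$. By Assumption \ref{a1},
\begin{equation}
\label{bounds}
b_t\geq\pi_t,\qquad 1-\pi_t\leq H_t\leq\lambda T(1-\pi_t).
\end{equation}

For a plan $I$ and $x>0$, let $\tau_x:=\min\{t: I_t\geq x\}$, where $\min\emptyset:=T+1$. We have
$$(I_t-S_t)^+=S_t^-+\int_0^\infty\one_{\{\tau_x\leq t,\ S_t<x\}}\d x,\qquad (S_t-I_t)^+=\int_0^\infty\one_{\{\tau_x>t,\ S_t\geq x\}}\d x.$$
Setting $c_0:=\E[\sum_t h_tS_t^-]\geq0$, Tonelli's theorem gives
\begin{equation}
\label{levels}
\C(I)=c_0+\int_0^\infty J_x(\tau_x)\,\d x,\qquad J_x(\tau):=\E\bigg[\sum_{t<\tau}b_t+H_\tau\bigg].
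\end{equation}
This formula, and \eqref{gap} below, extend to randomized plans by conditioning on the random numbers.

The value of the problem at level $x$ solves the backward equation
\begin{equation}
\label{V}
V_t=\min\big\{H_t,\ b_t+\E_t[V_{t+1}]\big\},\qquad V_{T+1}=0.
\end{equation}
Let $Y_t:=H_t-V_t$ and $R_t:=b_t+\E_t[V_{t+1}]-V_t$ be the losses from ordering and from waiting, respectively. In terms of the marginal cost $d_t:=h_t(1-\pi_t)-p_t\pi_t$ of period $t$,
\begin{equation}
\label{Y}
Y_t=\big(d_t+\E_t[Y_{t+1}]\big)^+,\qquad R_t=\big(d_t+\E_t[Y_{t+1}]\big)^-.
\end{equation}
Hence $0\leq Y_t\leq\lambda T$, $0\leq R_t\leq\lambda$ and $Y_tR_t=0$. Since $d_t$ is nondecreasing and left-continuous in $x$, so is $Y_t$, by backward induction. The same induction yields, for $x\leq x'$,
\begin{equation}
\label{Lip}
0\leq Y_t(x')-Y_t(x)\leq2\lambda\sum_{s=t}^T\P_t(x\leq S_s<x').
\end{equation}
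By \eqref{defs}, the bounds in \eqref{Lip} hold for $H_t(x')-H_t(x)$ as well.

\begin{definition}
The \emph{base capacity} is $\ell_t:=\sup\{x:Y_t(x)=0\}$. The plan that \emph{tracks} a process $\widehat\ell$ is $I_t:=0\vee\max_{s\leq t}\widehat\ell_s$.
\end{definition}

Notice that $\ell_t<\infty$, because $d_t(x)\to h_t$ as $x\to\infty$, and that $Y_t(x)=0$ if and only if $x\leq\ell_t$. The next result is a discrete-time, level-by-level form of the first-order conditions of \cite{BE, RS, FLR}; see also \cite{MT}. We write $\mu_t:=\min\{\pi_t,1-\pi_t\}$.

\begin{proposition}
\label{prop:FOC}
A plan is optimal for \eqref{OC} if and only if, for almost every $x>0$, almost surely,
\begin{equation}
\label{FOC}
R_t(x)=0\ \text{ for all }t<\tau_x,\qquad\text{and}\qquad Y_{\tau_x}(x)=0.
\end{equation}
The plan that tracks $\ell$ is optimal. Moreover,
\begin{equation}
\label{opt}
\C^\star=c_0+\int_0^\infty\E[V_1(x)]\,\d x,\qquad \E[V_1(x)]\geq\sum_{t=1}^T\E[\mu_t(x)].
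\end{equation}
\end{proposition}

\begin{proof}
The process $V_t+\sum_{s<t}(b_s-R_s)$ is a bounded martingale. Therefore, for every stopping time $\tau\leq T+1$,
\begin{equation}
\label{gap}
J_x(\tau)=\E[V_1]+\E\bigg[\sum_{t<\tau}R_t+Y_\tau\bigg].
\end{equation}
For the plan that tracks $\ell$, the time $\tau_x$ is the first zero of $Y(x)$, so that \eqref{FOC} holds. Since $\C^\star\leq\C(0)<\infty$, all claims except the last inequality follow from \eqref{levels} and \eqref{gap}. That inequality holds because, for every $\tau$,
$$J_x(\tau)=\E\bigg[\sum_{t=1}^T\Big(p_t\pi_t\one_{\{t<\tau\}}+h_t(1-\pi_t)\one_{\{t\geq\tau\}}\Big)\bigg]\geq\sum_{t=1}^T\E[\mu_t].\qedhere$$
\end{proof}

We now relax \eqref{FOC}. A unit can be ordered too early only once, while it can be postponed wrongly in every period. This is why the tolerance in the next definition is one-sided.

\begin{definition}
\label{def:mis}
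Let $\delta\in(0,1)$. A number $\widehat\ell_t$ \emph{misjudges} the level $x$ at a node of time $t$ if
$$x>\widehat\ell_t\ \text{ and }\ Y_t(x)=0,\qquad\text{or}\qquad x\leq\widehat\ell_t\ \text{ and }\ Y_t(x)>\delta H_t(x).$$
\end{definition}

\begin{theorem}
\label{thm:verify}
Let $\widehat\ell_t$ be computed from the current node and from independent random numbers. Suppose that, for every node and every $x>0$, the probability that $\widehat\ell_t$ misjudges $x$ is at most $\beta\mu_t(x)$. Then the plan $\widehat I$ that tracks $\widehat\ell$ satisfies
$$\C(\widehat I)\leq\frac{1+\beta\lambda T}{1-\delta}\,\C^\star.$$
\end{theorem}

\begin{proof}
Fix $x>0$, and let $\tau:=\tau_x=\min\{t:\widehat\ell_t\geq x\}$. If $t<\tau$ and $x$ is not misjudged at time $t$, then $Y_t>0$, and so $R_t=0$. If $\tau\leq T$ and $x$ is not misjudged at time $\tau$, then $Y_\tau\leq\delta H_\tau$. Each misjudgment adds at most $\lambda T$ to the last term of \eqref{gap}. Hence, using \eqref{opt},
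$$J_x(\tau)\leq\E[V_1]+\delta\,\E[H_\tau]+\beta\lambda T\sum_{t=1}^T\E[\mu_t]\leq(1+\beta\lambda T)\,\E[V_1]+\delta J_x(\tau).$$
Since $J_x(\tau)$ is finite, we can rearrange and integrate over $x$.
\end{proof}

\begin{remark}
As in \cite{LPRS}, linear ordering costs $k_t\geq0$ can be absorbed into the rates. With $k_{T+1}:=0$, the new rates are $h_t+k_t-k_{t+1}$ and $p_t-k_t+k_{t+1}$, which we require to be positive. The constant in \eqref{levels} becomes $c_0+\E[\sum_t(k_t-k_{t+1})S_t^+]$, which is nonnegative by summation by parts. Our guarantees are proved for the integral in \eqref{levels}, so they remain valid.
\end{remark}

\section{Existence of an Approximation Scheme}
\label{sec:scheme}

We can now state our main result. The letter $C$ denotes universal constants.

\begin{theorem}
\label{thm:main}
Let Assumptions \ref{a1} and \ref{a2} hold, and let $\varepsilon\in(0,1]$. There is a randomized algorithm that computes a number $\widehat\ell_t$ at any node, such that the plan $\widehat I$ that tracks $\widehat\ell$ satisfies
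$$\C(\widehat I)\leq(1+\varepsilon)\,\C^\star.$$
At every node, the expected number of simulator calls is at most
\begin{equation}
\label{time}
\lambda^5T^7\log^2(2\lambda T)\,\exp\big(C\log^3(2/\varepsilon)\big),
\end{equation}
and the expected number of other operations is at most $CT$ times this bound. If the $S_t$ are integer-valued, so are the orders.
\end{theorem}

We outline the argument before giving the lemmata on which it rests. By Theorem \ref{thm:verify}, the main task is to estimate the ratio
$$v_t:=V_t/H_t\in[0,1]\qquad(v_t:=1\text{ if }H_t=0)$$
with a small additive error. Solving \eqref{V} directly takes $T$ nested expectations. Also, under $\P$ the value $V_t$ may be determined by rare scenarios in which $H$ becomes large. We remove the second difficulty by using $H$ as num\'eraire, so that ordering always costs $1$ and waiting costs $b_t/H_t$. We then measure time by the accumulated cost of waiting, in steps of size $\kappa$. Nobody waits much longer than $1/\kappa$ steps to avoid a cost of $1$, and this removes the first difficulty.

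\subsection{A Backward Equation under a Tilted Prior}

Fix a level $x$ and $\kappa\in(0,1/2)$. A \emph{trial} at a node of time $t$ draws one scenario from the simulator. Given that scenario, it selects one of the outcomes
$$\textit{ring},\quad\textit{end},\quad\textit{move}\qquad\text{with probabilities}\qquad\frac{p_t\one_{\{S_t\geq x\}}}{2\lambda T},\quad\frac{\kappa\eta_t}{2\lambda T},\quad\frac{\kappa\sum_{s>t}\eta_s}{2\lambda T},$$
and it fails with the remaining probability.

Starting from a given node, we perform trials as follows. After a failure we stay at the same node. After a move we continue from the node of time $t+1$ of the scenario just drawn. A ring terminates the procedure and returns the current node. An end terminates it and returns a cemetery state $\partial$. For a bounded measurable function $\varphi$ on the nodes, let $\K\varphi$ be the expected value of $\varphi$ at the returned state, with $\varphi(\partial):=0$.

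\begin{lemma}
\label{lem:K}
The procedure makes at most $2\lambda T^2/\kappa$ simulator calls in expectation, and
\begin{equation}
\label{K}
(b_t+\kappa H_t)\,(\K\varphi)_t=b_t\varphi_t+\kappa\,\E_t\big[H_{t+1}(\K\varphi)_{t+1}\big].
\end{equation}
\end{lemma}

\begin{proof}
A trial succeeds with probability $(b_t+\kappa H_t)/(2\lambda T)$, which is at least $\kappa/(2\lambda T)$ by \eqref{bounds}. No move is possible at time $T$, so there are at most $T$ successful trials. This proves the first claim. For the second, condition on the first successful trial and use
$$\E_t\Big[(\K\varphi)_{t+1}\sum_{s>t}\eta_s\Big]=\E_t\big[H_{t+1}(\K\varphi)_{t+1}\big].\qedhere$$
\end{proof}

Moves therefore follow the prior whose one-step density is proportional to $H_{t+1}$, although $H$ is never computed. Define
\begin{equation}
\label{w}
w^0:=1,\qquad w^{j+1}:=\min\big\{1,\ \K(\kappa+w^j)\big\},\qquad n:=1+\bigg\lceil\frac{2\log(1/\kappa)}{\log(1+\kappa)}\bigg\rceil.
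\end{equation}
The number $n$ depends neither on the horizon nor on the model.

\begin{lemma}
\label{lem:w}
At every node, $v\leq w^n\leq v+2\kappa$.
\end{lemma}

\begin{proof}
At a node with $H_t=0$, equation \eqref{K} reads $(\K\varphi)_t=\varphi_t$, so that $w^n_t=1=v_t$. We treat the other nodes in two steps.
\vspace{0.15cm}

\emph{Step 1.} Since $\K$ is monotone, $w^j$ decreases to a limit $w$. By bounded convergence, $w=1\wedge u$, where $u:=\K(\kappa+w)\leq1+\kappa$. Set $U:=Hu$ and $U_{T+1}:=0$. Taking $\varphi=\kappa+w$ in \eqref{K}, we obtain the penalized backward equation
\begin{equation}
\label{pen}
U_t=b_t+\E_t[U_{t+1}]-\frac{b_t}{\kappa}\,(u_t-1)^+.
\end{equation}
We show by backward induction that $V\leq U\leq(1+\kappa)V$. Suppose that this holds at time $t+1$. If $u_t\leq1$, then $U_t=b_t+\E_t[U_{t+1}]\geq V_t$. If $u_t>1$, then $U_t\geq H_t\geq V_t$. For the upper bound, we have both $U_t\leq(1+\kappa)H_t$ and $U_t\leq b_t+(1+\kappa)\E_t[V_{t+1}]$, and \eqref{V} applies. Dividing by $H$, we conclude that $v\leq w\leq v+\kappa$.
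\vspace{0.15cm}

\emph{Step 2.} Let $a_j:=\kappa^{-1}(1+\kappa)^{-j}$. We claim that $\kappa+w^j\leq(1+a_j)(\kappa+w)$ at all nodes. This is clear for $j=0$. If it holds for $j$, then
\begin{equation}
\label{contr}
w^{j+1}\leq\min\{1,(1+a_j)u\}\leq(1+a_j)w.
\end{equation}
Since $w\leq1$, we have $w\leq(\kappa+w)/(1+\kappa)$, and the claim follows for $j+1$. By the choice of $n$, we have $a_{n-1}\leq\kappa$. Hence \eqref{contr} gives $w\leq w^n\leq w+\kappa$.
\end{proof}

\begin{proposition}
\label{prop:est}
For every node, every level and every $\beta_0\in(0,1/2)$, one can compute a number $\widehat v$ such that $|\widehat v-v|\leq5\kappa$ with probability at least $1-\beta_0$. The expected number of simulator calls is at most $\lambda T^2\log(1/\beta_0)\exp(C\log^3(1/\kappa))$.
\end{proposition}

\begin{proof}
Let $X_0,X_1,\dots,X_n$ be the Markov chain that starts at the given node, has the transitions of Lemma \ref{lem:K}, and is absorbed at $\partial$. Set
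$$G_j:=\kappa\sum_{i=1}^j\one_{\{X_i\neq\partial\}}+\one_{\{X_j\neq\partial\}}\in[0,1+n\kappa].$$
The recursion \eqref{w} is the dynamic programming equation for the problem of minimizing $\E[G_\sigma]$ over the stopping times $\sigma\leq n$ of this chain. The value of that problem is therefore $w^n(X_0)$.

We apply Lemma \ref{lem:A} to $G/(1+n\kappa)$ with accuracy $\kappa/(1+n\kappa)$. Since $n\leq C\kappa^{-1}\log(1/\kappa)$, this gives an estimate of $w^n(X_0)$ with mean absolute error at most $\kappa$, from at most $\exp(C\log^3(1/\kappa))$ transitions. The error exceeds $3\kappa$ with probability at most $1/3$. By Hoeffding's inequality, the median of $\lceil C\log(1/\beta_0)\rceil$ independent repetitions has error above $3\kappa$ with probability at most $\beta_0$. Lemmata \ref{lem:K} and \ref{lem:w} complete the proof.
\end{proof}

\subsection{Computing the Base Capacity}

It remains to pass from finitely many levels to all levels. Some care is needed, because Theorem \ref{thm:verify} requires an error probability proportional to $\mu_t(x)$, and $\mu_t(x)$ can be arbitrarily small.

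\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix a node of time $t$, and set
$$\delta:=\frac\varepsilon4,\quad q:=\frac1{4\lambda T},\quad\beta:=\varepsilon q,\quad\alpha:=\frac{\delta q^2}{16},\quad N:=\Big\lceil\frac1{\alpha^2}\log\frac{80T}{\beta q}\Big\rceil,\quad k:=\Big\lceil\frac{qN}2\Big\rceil.$$
We proceed in four steps.
\vspace{0.15cm}

\emph{Step 1: the algorithm.} Draw $N$ scenarios from $\P_t$. Let $\underline s$ and $\overline s$ be the $k$-th smallest and the $k$-th largest of the $N$ sampled values of $S_t$. List the distinct sampled values of $S_t,\dots,S_T$ that lie in $[\underline s,\overline s]$ as
$$\underline s=g_0<g_1<\dots<g_m=\overline s,\qquad m\leq NT.$$
For $j=1,\dots,m$, compute an estimate $\widehat v_j$ of $v_t(g_j)$ from fresh samples, using Proposition \ref{prop:est} with $\kappa:=\delta/20$ and $\beta_0:=\beta q/(40NT)$. If $j$ is the first index with $\widehat v_j<1-\delta/2$, return $\widehat\ell_t:=g_{j-1}$. If there is no such index, return $\widehat\ell_t:=g_m$.

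We have $N\leq C\varepsilon^{-2}(\lambda T)^4\log(2\lambda T/\varepsilon)$, and at most $NT$ estimates are computed. This gives \eqref{time} and the bound on the other operations. The output is a sampled value of some $S_s$, which proves the claim on integer orders.
\vspace{0.15cm}

\emph{Step 2: extreme levels.} If $\pi_t(x)\leq q$, then $d_t(x)\geq1-q-\lambda q>0$. If $1-\pi_t(x)\leq q$, then \eqref{bounds} gives $H_t(x)\leq1/4<b_t(x)$. By \eqref{Y} and \eqref{V}, respectively,
\begin{equation}
\label{extreme}
\pi_t(x)\leq q\ \Longrightarrow\ Y_t(x)>0,\qquad\qquad1-\pi_t(x)\leq q\ \Longrightarrow\ Y_t(x)=0.
\end{equation}

Suppose that $\mu:=\mu_t(x)<q/20$. If $\mu=\pi_t(x)$, then by \eqref{extreme} the level $x$ can be misjudged only if $x\leq\widehat\ell_t\leq\overline s$. This requires at least $k$ of the $N$ samples to satisfy $S_t\geq x$. If $\mu=1-\pi_t(x)$, then $x$ can be misjudged only if $x>\widehat\ell_t\geq\underline s$. This requires at least $k$ samples to satisfy $S_t<x$. In both cases the probability is at most
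$$\binom Nk\mu^k\leq\Big(\frac{2e\mu}q\Big)^k\leq\frac{2e\mu}q\,e^{-(k-1)}\leq\beta\mu.$$
Here we have used $2e\mu/q\leq e/10\leq1/e$ and $k\geq\log(80/(\beta q))$.
\vspace{0.15cm}

\emph{Step 3: the other levels.} Let $\mathcal G$ be the event that, for every $s\geq t$, the empirical distribution function of $S_s$ is uniformly within $\alpha$ of the true one under $\P_t$, and that $|\widehat v_j-v_t(g_j)|\leq\delta/4$ for every $j$. The Dvoretzky--Kiefer--Wolfowitz inequality \cite{Mas} bounds the probability of a deviation larger than $\alpha$ by $2e^{-2N\alpha^2}$ for each $s$. Hence $\mathcal G$ fails with probability at most
$$2Te^{-2N\alpha^2}+NT\beta_0\leq\beta q/20.$$

We claim that no level is misjudged on $\mathcal G$. If $x\leq g_0$, fewer than $k$ samples satisfy $S_t<x$. Then $1-\pi_t(x)\leq q/2+\alpha\leq q$, and so $Y_t(x)=0$. In the same way, $x>g_m$ implies $Y_t(x)>0$. Since $g_0\leq\widehat\ell_t\leq g_m$, these levels are not misjudged.

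Now let $x\in(g_{j-1},g_j]$. At least $k$ samples satisfy $S_t<x$, so that
$$H_t(g_j)\geq H_t(x)\geq1-\pi_t(x)\geq q/2-\alpha\geq q/4.$$
No sampled value lies in $(g_{j-1},g_j)$, and therefore $\P_t(x\leq S_s<g_j)\leq2\alpha$ for all $s\geq t$. By \eqref{Lip}, both $Y_t(g_j)-Y_t(x)$ and $H_t(g_j)-H_t(x)$ lie in $[0,\Delta]$, where $\Delta:=4\lambda T\alpha=\delta q/16$. Recall that $Y_t=(1-v_t)H_t$. If $\widehat v_j\geq1-\delta/2$, then
$$Y_t(x)\leq Y_t(g_j)\leq\tfrac34\delta H_t(g_j)\leq\tfrac34\delta\big(H_t(x)+\Delta\big)\leq\delta H_t(x).$$
If $\widehat v_j<1-\delta/2$, then
$$Y_t(x)\geq Y_t(g_j)-\Delta>\tfrac14\delta H_t(g_j)-\Delta\geq0.$$
The first case covers every $x\in(g_0,\widehat\ell_t]$. If $\widehat\ell_t<g_m$, the second case covers the interval just above $\widehat\ell_t$, and then $Y_t>0$ on all of $(\widehat\ell_t,\infty)$ by monotonicity. The claim is proved. In particular, a level with $\mu_t(x)\geq q/20$ is misjudged with probability at most $\beta q/20\leq\beta\mu_t(x)$.
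\vspace{0.15cm}

\emph{Step 4: conclusion.} By Steps 2 and 3, Theorem \ref{thm:verify} applies. It gives the ratio $(1+\varepsilon/4)/(1-\varepsilon/4)$, which is at most $1+\varepsilon$.
\end{proof}

\begin{remark}
\begin{enumerate}
\item A polynomial dependence on $\lambda$ is unavoidable, even for a constant ratio $c$. Take $T=1$, $h_1=1$, $p_1=\lambda\geq4c$ and $S_1\in\{0,1\}$. An algorithm must order nothing when all its samples are zero, since $\C^\star=0$ if $S_1\equiv0$. Suppose that it makes fewer than $\lambda/(8c)$ calls, and let $\P(S_1=1)=4c/\lambda$. With probability greater than $1/2$ it sees only zeros. Its cost then exceeds $2c$, while $\C^\star\leq1$.
\item The bound \eqref{time} is quasi-polynomial, and not polynomial, in $1/\varepsilon$, and we have not optimized its exponents. Our proof relies on \eqref{levels}, so it does not cover capacities, lost sales or fixed ordering costs.
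\end{enumerate}
\end{remark}

\subsection{Multiple Priors}

Suppose now that the firm faces Knightian uncertainty, described by $M\geq2$ models $\P^1,\dots,\P^M$. Let $\C^i$ be the cost \eqref{cost} under $\P^i$. Following \cite{FLR}, we look for the base capacity and the worst-case prior together. We do so by the multiplicative weights method \cite{FS}.

\begin{theorem}
\label{thm:priors}
Suppose that each $\P^i$ satisfies Assumptions \ref{a1} and \ref{a2}, and that $|S_t|\leq\bar S$. Suppose also that, for every $t$, the $M$ laws of $(Z_1,\dots,Z_t)$ have densities with respect to a common measure, and that these can be evaluated. Let $\varepsilon\in(0,1]$, $\gamma>0$ and $r:=\lceil2(\lambda T\bar S/\gamma)^2\log M\rceil$. After $rM$ simulated runs of the scheme of Theorem \ref{thm:main}, one obtains a randomized plan $\widehat I$ such that
$$\max_i\C^i(\widehat I)\leq(1+\varepsilon)\inf_I\max_i\C^i(I)+\gamma.$$
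\end{theorem}

\begin{proof}
For a probability vector $\vartheta$, the transition kernels of $\P^\vartheta:=\sum_i\vartheta_i\P^i$ are posterior-weighted averages of the given kernels, and so they can be simulated. Let $I^\vartheta$ be the plan of Theorem \ref{thm:main} under $\P^\vartheta$. It takes values in $[0,\bar S]$, so its realized cost lies in $[0,B]$, where $B:=2\lambda T\bar S$. Moreover,
\begin{equation}
\label{mix}
\sum_i\vartheta_i\,\C^i(I^\vartheta)\leq(1+\varepsilon)\inf_I\sum_i\vartheta_i\,\C^i(I)\leq(1+\varepsilon)\inf_I\max_i\C^i(I).
\end{equation}

For $j=1,\dots,r$, choose $\vartheta^j_i$ proportional to $\exp\big(B^{-1}\sqrt{8r^{-1}\log M}\sum_{l<j}y_i^l\big)$. Here $y^j_i$ is the realized cost of $I^{\vartheta^j}$ on a fresh scenario drawn from $\P^i$. The regret bound for exponential weights \cite[Theorem 2.2]{CL} states that, for every $i$,
$$\frac1r\sum_{j=1}^ry_i^j\leq\frac1r\sum_{j=1}^r\sum_{i'}\vartheta^j_{i'}y^j_{i'}+B\sqrt{\frac{\log M}{2r}}.$$
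Let $\widehat I$ be the plan $I^{\vartheta^j}$ for a uniformly drawn index $j$. Given $\vartheta^j$, the mean of $y_i^j$ is $\C^i(I^{\vartheta^j})$. Taking expectations and using \eqref{mix} proves the claim.
\end{proof}

\section{Explicit Solution in a Setting with Demand Forecasts Only}
\label{sec:forecast}

\subsection{Setting}

In this section we drop Assumption \ref{a2}. The firm knows the current law of the demands, but it does not know how that law will be revised.

\begin{definition}
A policy is \emph{forecast-based} if it determines $I_t$ from the lead time, the horizon, the cost rates, the observed demands, the laws of $(S_1,\dots,S_T)$ under $\P_1,\dots,\P_t$, and independent random numbers, by a rule that is the same for all models.
\end{definition}

The myopic and the dual-balancing policies are forecast-based. Recalling \eqref{defs}, we set
$$A_t(x):=\sum_{s=1}^t\frac{b_s(x)}{H_s(x)}\in[0,\infty],\qquad F(a):=\frac{e^{a\wedge1}-1}{e-1},$$
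with $A_0:=0$. By \eqref{bounds}, $b_s>0$ whenever $H_s=0$, and the ratio is then $+\infty$. The function $A_t$ is nondecreasing in $t$, and nonincreasing and left-continuous in $x$.

\subsection{A Policy with Guarantee $e/(e-1)$}

\begin{theorem}
\label{thm:upper}
Under Assumption \ref{a1}, the deterministic forecast-based plan
\begin{equation}
\label{explicit}
I_t:=\int_0^\infty F\big(A_t(x)\big)\,\d x
\end{equation}
satisfies $\C(I)\leq\frac e{e-1}\,\C^\star$.
\end{theorem}

\begin{proof}
The integral is almost surely finite. Indeed, $F(a)\leq a$, and for large $x$ we have $A_t(x)\leq2\lambda\sum_{s\leq t}\pi_s(x)$, which is integrable at infinity.

Let $\theta\in(0,1)$ be an independent random variable with distribution function $F$. Let $I^\theta$ be the plan that tracks $\sup\{x:A_t(x)\geq\theta\}$. Its ordering times are $\tau^\theta_x=\min\{t:A_t(x)\geq\theta\}$, and its average over $\theta$ is \eqref{explicit}. By convexity, $\C(I)\leq\C(I^\theta)$. In view of \eqref{levels} and \eqref{opt}, it is enough to prove that $J_x(\tau_x^\theta)\leq\frac e{e-1}J_x(\tau)$ for every $x>0$ and every stopping time $\tau$.

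We use the tilted prior once more. With the convention $0\cdot\infty=0$,
$$\E\bigg[\sum_{s=1}^T\eta_sA_{s\wedge(\tau-1)}\bigg]=\E\bigg[\sum_{t<\tau}\frac{b_t}{H_t}\sum_{s\geq t}\eta_s\bigg]=\E\bigg[\sum_{t<\tau}b_t\one_{\{H_t>0\}}\bigg].$$
It follows that
\begin{equation}
\label{ski}
J_x(\tau)\geq\E\bigg[\sum_{s=1}^T\eta_s\Big(A_{s\wedge(\tau-1)}+\one_{\{\tau\leq s\}}\Big)\bigg].
\end{equation}
Equality holds for $\tau_x^\theta$, because $H_t>0$ for all $t<\tau^\theta_x$.

For any $\tau$, the inner bracket in \eqref{ski} is at least $a:=A_s\wedge1$. For $\tau^\theta_x$, it is at most $1+\theta$ if $\theta\leq a$, and it equals $a$ otherwise. Its average over $\theta$ is thus at most
$$\frac1{e-1}\bigg(\int_0^a(1+\theta)e^\theta\,\d\theta+a\int_a^1e^\theta\,\d\theta\bigg)=\frac{e}{e-1}\,a.\qedhere$$
\end{proof}

As mentioned in the Introduction, the estimate for one level is that of \cite{KMMO, MaT}. The monotonicity of $A_t$ in $x$ is what allows the levels to be assembled into a single plan.

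\subsection{Verifying that the Constant Cannot Be Improved}

\begin{theorem}
\label{thm:lower}
Suppose that a forecast-based policy, possibly randomized, costs at most $c\,\C^\star$ in every model satisfying Assumption \ref{a1}. Then $c\geq e/(e-1)$.
\end{theorem}

\begin{proof}
Take integers $2\leq n\leq K\leq T$, and let $L=T$, $h_t=1$ and $p_t=T/n$. There is no initial inventory. The only demand occurs in period $L+1$, and it equals $0$ or $1$ with equal probabilities. Denoting it by $S$, we have $S_t=S$ for all $t$. In model $k\in\{1,\dots,T\}$, the signals $Z_1,\dots,Z_k$ are constant and $Z_{k+1}$ reveals $S$. The firm can either order one unit at once or wait for the signal. Hence, in model $k$,
$$\C^\star\leq\frac T2\min\Big\{\frac kn,1\Big\}.$$

Up to time $k$, the policy receives the same input in model $k$ as in model $T$, and its orders are independent of $S$. Let $y_t:=\E[I_t\wedge1]$ in model $T$. In model $k$, we count the backlog of the periods $t\leq k$ when $S=1$, and the holding cost of the periods $t\geq k$ when $S=0$. This gives
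$$\C(I)\geq\frac T{2n}\sum_{t\leq k}(1-y_t)+\frac{T-k+1}2\,y_k.$$
Consequently, for all $k\leq K$,
\begin{equation}
\label{low}
\Big(1-\frac KT\Big)\bigg(\frac1n\sum_{t\leq k}(1-y_t)+y_k\bigg)\leq c\min\Big\{\frac kn,1\Big\}.
\end{equation}
Let $\omega_k:=\frac1n(1-\frac1n)^{k-1}$. Then $\frac1n\sum_{k=t}^K\omega_k=\omega_t-\omega_{K+1}$, and $\sum_{k\geq1}\omega_k\min\{k/n,1\}=1-(1-\frac1n)^n$. Multiplying \eqref{low} by $\omega_k$ and summing over $k\leq K$, we find
$$\Big(1-\frac KT\Big)\sum_{t=1}^K(\omega_t-\omega_{K+1})\leq c\,\Big(1-\Big(1-\frac1n\Big)^n\Big).$$
We now let $T$, then $K$, and then $n$ tend to infinity, and obtain $1\leq c\,(1-1/e)$.
\end{proof}

\begin{remark}
Theorems \ref{thm:upper} and \ref{thm:lower} show that some knowledge of how forecasts will evolve, such as Assumption \ref{a2} provides, is necessary for any guarantee below $e/(e-1)$.
\end{remark}

\appendix

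\section{}
\label{app}

\renewcommand{\theequation}{A-\arabic{equation}}

Here we prove the lemma used in Proposition \ref{prop:est}. The iteration is a variant of the expansion of Goldberg and Chen \cite{GC}, which repeatedly subtracts the conditional expectation of a pathwise minimum. We truncate the remainder after each round, and this makes the convergence geometric.

\begin{lemma}
\label{lem:A}
Let $X_0,\dots,X_n$, $n\geq1$, be a Markov chain with a given initial state, whose transitions can be sampled. Let $G_j\in[0,1]$ be a known function of $(X_0,\dots,X_j)$, and let $\gamma\in(0,1/2)$. Then $\min_{\sigma\leq n}\E[G_\sigma]$ can be estimated with mean absolute error at most $\gamma$, using at most $\exp(C\log(2n)\log^2(1/\gamma))$ transitions, evaluations of $G$ and other operations.
\end{lemma}

\begin{proof}
In this proof $\E_j$ denotes the conditional expectation given $X_0,\dots,X_j$. Let $W_n:=G_n$ and $W_j:=\min\{G_j,\E_j[W_{j+1}]\}$. Then $W$ is the largest submartingale below $G$, and $W_0$ is the value to be estimated.
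\vspace{0.15cm}

\emph{Step 1.} Set $W^0:=0$ and $M_k:=(3/4)^k$. Given $W^k$, define
\begin{gather*}
c_j:=\E_j[W^k_{j+1}]-W_j^k,\qquad g_j:=\min\{G_j-W_j^k,\ M_k\},\\
\xi_j:=\min_{j\leq i\leq n}\Big\{\sum_{l=j}^{i-1}c_l+g_i\Big\},\qquad W^{k+1}_j:=W^k_j+\E_j[\xi_j].
\end{gather*}
We prove by induction that $W^k$ is a submartingale with
\begin{equation}
\label{inv}
0\leq W^k\leq G\qquad\text{and}\qquad0\leq W-W^k\leq M_k.
\end{equation}
This is clear for $k=0$. Assume it for $k$. Then $c_j\geq0$ and $0\leq\xi_j\leq g_j$, so that $0\leq W^{k+1}\leq G$. The inequality $\xi_j\leq c_j+\xi_{j+1}$ shows that $W^{k+1}$ is a submartingale. Hence $W^{k+1}\leq W$.

Fix $j$, and write $r_i:=W_i-W_i^k$, $B_i:=\sum_{l=j}^{i-1}c_l$ and $a:=M_k/2$. Then $r_i\leq g_i\leq M_k$, and $(B_i+r_i)_{i\geq j}$ is a submartingale. Let $\sigma$ be the first $i\geq j$ such that $B_i+g_i\leq a$, or $i=n$, or $B_{i+1}>a$. It is a stopping time because $B_{i+1}$ is known at time $i$, and it satisfies $B_\sigma\leq a$. On $\{\xi_j\leq a\}$, since $B$ is nondecreasing, $\sigma$ is the first $i$ with $B_i+g_i\leq a$. Therefore
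$$B_\sigma+r_\sigma\leq a+M_k\one_{\{\xi_j>a\}}\leq a+2\xi_j.$$
Optional sampling gives $r_j\leq M_k/2+2\E_j[\xi_j]$. It follows that
$$W_j-W_j^{k+1}=r_j-\E_j[\xi_j]\leq r_j/2+M_k/4\leq M_{k+1},$$
which completes the induction.
\vspace{0.15cm}

\emph{Step 2.} Fix an integer $N$. We define an estimator $\widehat W^k$ at every history, starting from $\widehat W^0:=0$ and using fresh samples in each call. To compute $\widehat W^{k+1}$ at a history of time $j$, draw $N$ continuations up to time $n$. At each history along each continuation, estimate $W^k$ by $\widehat W^k$, and estimate its one-step conditional mean by averaging $\widehat W^k$ over $N$ sampled successors. Insert these estimates in the formula for $\xi_j$, and average over the continuations. Add $\widehat W^k$ at the initial history, and project the result onto $[0,1]$.

Let $e_k$ be the supremum over all histories of the mean absolute error of $\widehat W^k$. Each $c_l$ is estimated with mean absolute error at most $2e_k+N^{-1/2}$, and each $g_i$ with mean absolute error at most $e_k$. The error in $\xi_j$ is at most the sum of these errors, and $\xi_j\in[0,1]$. Hence
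$$e_{k+1}\leq e_k+n\big(2e_k+N^{-1/2}\big)+(n+1)e_k+N^{-1/2}\leq5n\big(e_k+N^{-1/2}\big),$$
and so $e_k\leq(10n)^kN^{-1/2}$.

Choose $k:=\lceil\log(2/\gamma)/\log(4/3)\rceil$ and $N:=\lceil4\gamma^{-2}\rceil(10n)^{2k}$. By \eqref{inv}, we obtain $\E|\widehat W_0^k-W_0|\leq e_k+M_k\leq\gamma$. Each call makes at most $CnN^2$ recursive calls, transitions and other operations. The total is thus at most $(CnN^2)^k\leq\exp(Ck^2\log(2n))$, as claimed.
\end{proof}

\end{document}
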